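\documentclass[11pt]{amsart}
\usepackage[authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\M{{\mathcal M}}
\def\CC{{\mathcal C}}
\def\SS{{\mathcal S}}
\def\NN{{\mathcal N}}
\def\LL{{\mathcal L}}
\def\RR{{\mathcal R}}
\def\crit{{\rm crit}}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{ex}{Example}
\newtheorem{pb}{Problem}
\newtheorem{proc}{Procedure}

\begin{document}
\title[Selection for an unknown distance]{Estimator selection with respect to an unknown Hellinger distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fixed design regression with an unknown error density $q$, and measure the quality of an estimator by the Hellinger distance that $q$ induces. The likelihood, the loss and the metric dimensions of the models are then all unknown. We show that estimator selection can nevertheless be carried out as if $q$ were given. For any countable family of models, we build a criterion which does not involve $q$ and is equivalent to the loss, uniformly over $\R^{n}$, up to the usual sum of an approximation term, a metric dimension and a weight. There is no term for the estimation of $q$ and no logarithmic loss, and the observations need only be independent. The density may be any log-concave one, in which case the regression function is estimated up to an additive constant. It may also be any symmetric unimodal density satisfying the condition of Cs\"org\H{o} and R\'ev\'esz, which allows for Cauchy tails. On every bounded convex set, one estimator attains the minimax risk of a statistician who knows $q$, within constants when $q$ is regular and within logarithmic factors otherwise.
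\end{abstract}
\maketitle

\section{Introduction}
We observe $n$ independent real random variables $X_{1},\ldots,X_{n}$ with unknown distributions $P=(P_{1},\ldots,P_{n})$. We describe them, perhaps wrongly, by the equations
\begin{equation}\label{reg}
X_{i}=f_{i}+\eps_{i},\qquad i=1,\ldots,n,
\end{equation}
where the $\eps_{i}$ are i.i.d.\ with density $q$. The vector $f\in\R^{n}$ is to be estimated, and $q$ is not known.

Let $h$ be the Hellinger distance, normalised so that $h\le1$. For two $n$-tuples of distributions, set $H^{2}(P,Q)=\sum_{i}h^{2}(P_{i},Q_{i})$. For $g\in\R^{n}$, we denote by $q_{g}$ the $n$-tuple of the densities $q(\cdot-g_{i})$, and we put
\[
h_{q}(t)=h\big(q,q(\cdot-t)\big)\quad(t\in\R),\qquad H_{q}^{2}(t)=\sum_{i=1}^{n}h_{q}^{2}(t_{i})\quad(t\in\R^{n}).
\]
Near $0$, $h_{q}^{2}(t)$ is of order $t^{2}$ for Gaussian or Cauchy errors, $|t|^{3/2}$ for the semicircle law, and $|t|$ for uniform or exponential errors. The best rates for estimating $f$ vary accordingly.

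Let $G$ be the distribution function of $q$, let $J=\{0<G<1\}$ and $\Gamma=\log[G/(1-G)]$. We say that $q$ has {\it index} $\kappa\ge1$ if it is positive on $J$, vanishes elsewhere and satisfies
\begin{equation}\label{CR}
|\log q(x)-\log q(x')|\le\kappa\,|\Gamma(x)-\Gamma(x')|\quad\mbox{for all }x,x'\in J.
\end{equation}
For a smooth $q$ this reads $G(1-G)|q'|\le\kappa q^{2}$, which is the condition of \citet{CR}. It is free of the scale and allows $q$ to jump at the ends of its support. We treat two situations, each with its own subspace $\CC$ of $\R^{n}$.

\begin{ex}[Symmetric errors]\label{exS}
The density $q$ is even, nonincreasing on $\R_{+}$ and has index $\kappa$. We set $\CC=\{0\}$. The value $\kappa=1$ covers all symmetric unimodal densities with a nondecreasing hazard rate on $\R_{+}$. The value $\kappa=1/(1+s)$ covers the symmetric $s$-concave densities for $-1<s\le0$, see \citet{LMW}. Thus the Cauchy density and $[2(1+|x|)^{2}]^{-1}$ have index $2$.
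\end{ex}

\begin{ex}[Log-concave errors]\label{exA}
The density $q$ is log-concave and need not be symmetric. It has index $\kappa=1$, because $q/G$ is nonincreasing and $q/(1-G)$ is nondecreasing on $J$. The vector $f$ is only identifiable up to an additive constant, and $\CC$ is the space of constant vectors.
\end{ex}

In both cases, the distance between two parameters and the loss of a parameter are
\[
d_{q}(g,g')=\inf_{c\in\CC}H_{q}(g-g'+c)\quad\mbox{and}\quad d_{q}(P,g)=\inf_{c\in\CC}H(P,q_{g+c}).
\]
These quantities obey the triangle inequalities and are bounded by $\sqrt n$. When \eqref{reg} holds, $d_{q}(P,g)=d_{q}(f,g)$.

Our results take the following form. We are given a countable family $\{S_{m},\ m\in\M\}$ of nonempty subsets of $\R^{n}$, the {\it models}, and weights such that
\begin{equation}\label{kraft}
\sum_{m\in\M}e^{-\Delta_{m}}\le1.
\end{equation}
We are also given estimators $\hat f_{\lambda}$, $\lambda\in\Lambda$, computed from the same observations in any way, each $\hat f_{\lambda}$ lying in a possibly random model $S_{\hat m(\lambda)}$. Without using $q$, we select $\hat\lambda$ in such a way that, for every $P$ and every $q$,
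\begin{equation}\label{oracle}
\E\left[d_{q}^{2}(P,\hat f_{\hat\lambda})\right]\le C\,\E\left[\inf_{\lambda\in\Lambda}\left\{d_{q}^{2}(P,\hat f_{\lambda})+D_{q}(S_{\hat m(\lambda)})+\Delta_{\hat m(\lambda)}\right\}\right].
\end{equation}
In this inequality,
\begin{itemize}
\item the constant $C$ only depends on $\kappa$, and is therefore universal for log-concave errors;
\item the number $D_{q}(S)$ is the metric dimension of $S$ at the critical scale, computed for the unknown distance $d_{q}$;
\item nothing is assumed about the models, the estimators or the marginals $P_{i}$.
\end{itemize}

For a known $q$, bounds of this kind come from the work of \citet{LeCam} and \citet{Birge83,Birge06} on estimators built from tests. \citet{Baraud} extended them to the selection among arbitrary estimators. Section~7 of his paper is our starting point: it deals with \eqref{reg} when $q$ is known and $h_{q}(t)$ is of order $|t|$. The $\rho$-estimators of \citet{BBS} dispense with this regularity and can select $q$ from a list. However, they estimate the pair $(q,f)$, so that their bounds include the error made on $q$. Over the log-concave densities this error is of order $n^{1/5}$ in our normalisation, see \citet{KS}. It then dominates the risk of parametric models and of sufficiently smooth nonparametric ones. No such term appears in \eqref{oracle}.

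That the ignorance of $q$ might cost nothing was suggested by \citet{Stein}. It was proved asymptotically, in a fixed dimension and with finite Fisher information, by \citet{Stone} and \citet{Bickel}. Nonasymptotic results that cover irregular densities are recent. For a location parameter, \citet{KXZ} treat some compactly supported laws. \citet{CV} attain the two-point Hellinger rate, up to logarithmic factors, for mixtures of symmetric log-concave densities with a common centre. They also show that this is impossible over all symmetric unimodal densities, so that some restriction like \eqref{CR} is needed. \citet{WG} remove the logarithmic factors for symmetric unimodal densities with a monotone hazard rate. \citet{CS} obtain nearly optimal estimators in linear regression with symmetric log-concave errors and their mixtures, and study the computational cost. These works concern a location parameter or a linear model. We know of no earlier result for general models. There a new difficulty arises: a model must be discretized for a distance that is itself unknown.

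Several of our tools are borrowed. Conditional tests based on signs or permutations are classical, see \citet{Rohde} for their use in nonparametric regression. The description of $h_{q}$ by gaps between dyadic quantiles is due to \citet{WG}, and Proposition~\ref{P1}$(ii)$ extends it. Localisation by successive nets goes back to \citet{LeCam} and is used by \citet{Neykov}. Intersecting balls of decreasing radii is the idea of \citet{Lepski}. Rounding on a randomly shifted grid, in order to make a statistic reproducible, appears in \citet{ILPS}.

Our results have limits. The procedure is not computationally efficient, and it does not cover all the mixtures of \citet{CV}. For irregular errors, the metric dimension can overestimate the minimax risk by a logarithmic factor, whether or not $q$ is known.

Section~\ref{S2} describes a test and an estimator of the distance, neither of which uses $q$. The selection procedure and the main theorem are in Section~\ref{S3}. Section~\ref{S4} applies them to variable selection and nonparametric regression, and Section~\ref{S5} gives lower bounds. The proofs are gathered in Section~\ref{S6}.

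Throughout, $q$ is as in Example~\ref{exS} or Example~\ref{exA}. The statistician knows which example is used, and knows $\kappa$. Unless otherwise stated, $c,C$ are positive constants that only depend on $\kappa$ and may change between occurrences, and $a\asymp b$ means $cb\le a\le Cb$. We write $\norm{\cdot}$ for the Euclidean norm, and agree that $0/0=0$ and $a/0=+\infty$ for $a>0$. To avoid questions of measurability, $\Lambda$ is countable and the procedure is run on a countable dense subset of each model. This does not change $d_{q}(P,S)=\inf_{g\in S}d_{q}(P,g)$ and does not increase $D_{q}(S)$.

\section{Basic formulas and basic ideas}\label{S2}
\subsection{A formula for $h_{q}$}
The function $h_{q}$ is even and subadditive. It is also nondecreasing on $\R_{+}$. Indeed, $1-h_{q}^{2}(t)$ is the integral over $a,a'>0$ of the length of $I_{a}\cap(I_{a'}+t)$, where the sets $I_{a}=\{\sqrt q>a\}$ are nested intervals.

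Define the {\it local scale} by $\ell=G(1-G)/q$ on $J$ and $\ell=0$ elsewhere, and put
\[
\chi(t,x)=1\wedge\frac{|t|}{\ell(x)}.
\]

\begin{prop}\label{P1}
Let $x,t\in\R$ and $\theta\in(0,1]$.
\begin{itemize}
\item[$(i)$] If $|t'|\vee|t''|\le|t|$, then
\[
|q(x+t')-q(x+t'')|\le C\chi(t,x)\,[q(x+t')+q(x+t'')].
\]
\item[$(ii)$] $h_{q}^{2}(t)\asymp\int\chi^{2}(t,u)\,q(u)\,du$.
\item[$(iii)$] $h_{q}^{2}(\theta t)\le C\theta\,(1+t^{2}\norm{q}_{\infty}^{2})\,h_{q}^{2}(t)$.
\end{itemize}
\end{prop}

Hence $h_{q}$ is determined, up to constants, by the order of magnitude of $\ell$. This is much easier to estimate than $q$.

\subsection{A test that does not use $q$}\label{Stest}
Given a finite list of real numbers, let $N_{-}(x)$ and $N_{+}(x)$ be the numbers of its terms that are $\le x$ and $\ge x$. For an integer $K\ge1$, set $\hat\ell_{K}(x)=0$ if $N_{-}(x)\wedge N_{+}(x)\le K$, and otherwise
\[
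\hat\ell_{K}(x)=\inf\left\{\delta>0:\ N_{-}(x-\delta)\le\tfrac12N_{-}(x)\ \mbox{ or }\ N_{+}(x+\delta)\le\tfrac12N_{+}(x)\right\}.
\]
Put $\hat\chi_{K}(t,x)=1\wedge(|t|/\hat\ell_{K}(x))$.

Fix $g,g'\in\R^{n}$, and let $t=g'-g$ and $r=X-g$. We group the indices into blocks $b$. Each block has a shift $\delta_{b}\ge0$, a sign $s_{b}\in\{-1,0,1\}$ and a reduced observation $a_{b}$.
\begin{itemize}
\item In Example~\ref{exS}, the blocks are the singletons $b=\{i\}$, with
\[
\delta_{b}=|t_{i}|,\qquad s_{b}={\rm sign}(t_{i}r_{i}),\qquad a_{b}=|r_{i}|.
\]
The list used in $\hat\ell_{K}$ is $r_{1},-r_{1},\ldots,r_{n},-r_{n}$.
\item In Example~\ref{exA}, we sort the $t_{i}$, breaking ties by index. For $k\le n/2$, the index $i$ of the $k$-th largest is paired with the index $j$ of the $k$-th smallest. For $b=\{i,j\}$,
\[
\delta_{b}=t_{i}-t_{j},\qquad s_{b}={\rm sign}(r_{i}-r_{j}),\qquad a_{b}=(r_{i}\wedge r_{j},\,r_{i}\vee r_{j}).
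\]
The list used in $\hat\ell_{K}$ is $r_{1},\ldots,r_{n}$.
\end{itemize}
The weights and the test statistic are
\[
u_{b}^{K}=\max_{i\in b}\hat\chi_{K}(\delta_{b},r_{i}),\qquad
T(g,g')=\sup_{K\ge1}\left[\frac{\langle s,u^{K}\rangle}{\|u^{K}\|}-2\sqrt{\log K}\right]_{+}.
\]
The statistic does not change when an element of $\CC$ is added to $g$ or to $g'$.

If $g$ is the true parameter, the signs are fair coins given the $a_{b}$, whatever $q$. The weights do not depend on these signs. If $g'$ is the true parameter, all the signs are biased in the same direction. For this reason it is enough to know the right weights up to a constant factor.

\begin{prop}\label{P2}
There is a constant $C_{0}\ge1$ such that, for all $P$, $g$, $g'$ and $\xi\ge1$, with probability at least $1-Ce^{-\xi}$,
\begin{align}
T(g,g')&\le C_{0}\left[d_{q}(P,g)+\sqrt\xi\right],\label{null}\\
d_{q}(P,g)&\le C_{0}\left[T(g,g')+d_{q}(P,g')+\sqrt\xi\right].\label{power}
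\end{align}
\end{prop}

The {\it winner} of a finite nonempty set $\NN\subset\R^{n}$ is a minimizer over $g\in\NN$ of $\max_{g'\in\NN}T(g,g')$, ties being broken by a fixed rule. If \eqref{null} and \eqref{power} hold for all pairs in $\NN$, the winner $\hat g$ satisfies
\begin{equation}\label{winner}
d_{q}(P,\hat g)\le2C_{0}^{2}\left[d_{q}(P,g^{\circ})+\sqrt\xi\right]\quad\mbox{for all }g^{\circ}\in\NN.
\end{equation}
To see this, apply \eqref{power} to $(\hat g,g^{\circ})$, and bound $T(\hat g,g^{\circ})$ by $\max_{g'}T(g^{\circ},g')$.

\subsection{An estimator of the distance}
Assume that $n\ge4$, and let $K_{0}$ be the power of $2$ in $(n/8,n/4]$. Let $K\in[1,K_{0}]$ be a power of $2$. A {\it profile of depth $K$} is a family $v=(v_{k})$ of elements of $2^{\Z}$, indexed by $k=K,2K,4K,\ldots,K_{0}$. It defines a pseudo-distance $d_{v}$ by
\[
\varphi_{v}(t)=\sum_{k}\frac kn\left(1\wedge\frac{|t|}{v_{k}}\right)^{2},\qquad
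d_{v}^{2}(g,g')=\inf_{c\in\CC}\sum_{i=1}^{n}\varphi_{v}(g_{i}-g'_{i}+c_{i}).
\]
Let $x(\cdot)=G^{-1}$, and let $z_{1}\le\ldots\le z_{n}$ be the ordered coordinates of $X-g$. The true and the empirical gaps are
\begin{align*}
w_{k}&=\left[x\left(\tfrac{2k}n\right)-x\left(\tfrac kn\right)\right]\wedge\left[x\left(1-\tfrac kn\right)-x\left(1-\tfrac{2k}n\right)\right],\\
\hat w_{k}(g)&=(z_{2k}-z_{k})\wedge(z_{n+1-k}-z_{n+1-2k}).
\end{align*}
We call a profile {\it faithful} if $1/2\le v_{k}/w_{k}\le8$ for all $k$.

\begin{prop}\label{P3}
There are constants $C_{1},A_{1}\ge1$, and for each $\theta>0$ a constant $C(\theta)$, with the following properties.
\begin{itemize}
\item[$(i)$] If $v$ is a faithful profile of depth $K$, then on $\R^{n}\times\R^{n}$
\[
d_{v}\le C_{1}d_{q}\quad\mbox{and}\quad d_{q}\le C(\theta)\,d_{v}+\theta\sqrt K.
\]
\item[$(ii)$] If $\xi\ge1$ and $K\ge A_{1}[d_{q}^{2}(P,g)+\xi]$, then with probability at least $1-Ce^{-\xi}$,
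\begin{equation}\label{gaps}
\left|\log_{2}\frac{\hat w_{k}(g)}{w_{k}}\right|\le\frac14\left(\frac Kk\right)^{1/4}\quad\mbox{for }k=K,2K,\ldots,K_{0}.
\end{equation}
\end{itemize}
\end{prop}

A point with a loss of order $K$ thus reveals the distance at the scale $\sqrt K$. The distance at this scale allows us to discretize the models and to find a point with half this loss. We shall repeat these two operations.

The nets then depend on the data through the profile. A union bound over all faithful profiles would add a term $\log n$ to the risk. To avoid it, we draw independent uniform variables $U_{1},U_{2},U_{4},\ldots,U_{K_{0}}$ on $[0,1]$, independent of $X$. The {\it empirical profile} of depth $K$ at $g$ is
\begin{equation}\label{round}
v_{k}=2^{\lceil\log_{2}\hat w_{k}(g)+U_{k}\rceil},\qquad k=K,2K,\ldots,K_{0}.
\end{equation}
The errors in \eqref{gaps} are summable. Consequently, on average over $U$, only a bounded number of profiles can result from them.

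\section{The main results}\label{S3}
Two constants that only depend on $\kappa$, a small $\epsilon$ and a large $\tau$, are fixed in Section~\ref{Smain}.

\begin{defi}
For $S\subset\R^{n}$ and $y>0$, let $N_{q}(S,y)$ be the supremum of the cardinalities of the subsets of $S$ whose mutual $d_{q}$-distances all lie in $(\sqrt y,4\sqrt y\,]$. We set
\[
D_{q}(S)=1\vee\sup\left\{y>0:\ \log N_{q}(S,y)>y/\tau\right\}.
\]
\end{defi}

This is the usual critical radius of a local entropy. It plays the part of $\tau\eta_{m}^{2}$ in Assumption~3 of \citet{Baraud}.

\subsection{The procedure}
We first define the sets of candidates, which do not depend on the data.

Let $v$ be a profile of depth $K$. For each $m$, fix a maximal subset $\SS_{m}(v)$ of $S_{m}$ whose mutual $d_{v}$-distances exceed $\epsilon\sqrt K$. Say that $m$ is {\it admissible} for $v$ if $\Delta_{m}\le\epsilon^{2}K$ and no $d_{v}$-ball of radius $2\sqrt K$ contains more than $e^{\epsilon^{2}K}$ points of $\SS_{m}(v)$. Let $\SS(v)$ be the union of the $\SS_{m}(v)$ over the admissible $m$. By \eqref{kraft}, such a ball contains at most $e^{2\epsilon^{2}K}$ points of $\SS(v)$.

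We also need a starting set that suits all noise levels. A profile of depth $K_{0}$ is a single number $v$, and $d_{v}$ is nonincreasing in $v$. Consider the maps from $S_{m}$ into $\{1,\ldots,\lfloor e^{\epsilon^{2}K_{0}}\rfloor\}$ whose level sets have $d_{v}$-diameter at most $\epsilon\sqrt{K_{0}}$. They form a compact set for the product topology, and these sets are nested as $v$ varies. Hence one map belongs to all those that are nonempty. We pick one point in each of its nonempty level sets, and no point if all these sets of maps are empty. Let $\SS_{0}$ gather the points so obtained from the models with $\Delta_{m}\le\epsilon^{2}K_{0}$. Then $|\SS_{0}|\le e^{2\epsilon^{2}K_{0}}$.

\begin{proc}\label{proc}
Let $g_{0}$ be the winner of $\SS_{0}$. For $j=0,1,\ldots$, as long as $K_{j}=2^{-j}K_{0}\ge1$, do the following.
\begin{itemize}
\item Compute the empirical profile $v^{j}$ of depth $K_{j}$ at $g_{j}$.
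\item Set $B_{j}=\{g\in\R^{n}:\ d_{v^{j}}(g,g_{j})\le\sqrt{K_{j}}\}$.
\item Let $g_{j+1}$ be the winner of $\SS(v^{j})\cap B_{j}$.
\end{itemize}
Stop as soon as a gap vanishes or a set of candidates is empty. For $g\in\R^{n}$, define
\[
\crit(g)=\min\left\{K_{j}:\ B_{j}\mbox{ is defined and }g\in B_{0}\cap\ldots\cap B_{j}\right\},
\]
with $\crit(g)=n$ if there is no such $j$ or if $n<4$.
\end{proc}

\subsection{The criterion estimates the loss}
Put
\[
\RR_{q}(P)=\inf_{m\in\M}\left\{d_{q}^{2}(P,S_{m})+D_{q}(S_{m})+\Delta_{m}\right\}.
\]

\begin{thm}\label{T1}
Let the weights satisfy \eqref{kraft}. For every $P$, every $q$ and every $\xi>0$, the following holds with probability at least $1-Ce^{-\xi}$. For all $g\in\R^{n}$,
\begin{align*}
d_{q}^{2}(P,g)&\le C\left[\crit(g)+\RR_{q}(P)+\xi\right],\\
\crit(g)&\le C\left[d_{q}^{2}(P,g)+\RR_{q}(P)+\xi\right].
\end{align*}
\end{thm}

The criterion takes finitely many values, so it attains its minimum on any nonempty set. Since Theorem~\ref{T1} is uniform in $g$, this set may depend on the data.

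\begin{cor}\label{C1}
Let $\{\hat f_{\lambda},\ \lambda\in\Lambda\}$ be arbitrary estimators, and let $\hat\lambda$ minimize $\crit(\hat f_{\lambda})$. With probability at least $1-Ce^{-\xi}$,
\[
d_{q}^{2}(P,\hat f_{\hat\lambda})\le C\left[\inf_{\lambda\in\Lambda}d_{q}^{2}(P,\hat f_{\lambda})+\RR_{q}(P)+\xi\right].
\]
If $\hat f_{\lambda}\in S_{\hat m(\lambda)}$ for all $\lambda$, then \eqref{oracle} holds.
\end{cor}

\begin{proof}
Apply the first inequality of Theorem~\ref{T1} to $\hat f_{\hat\lambda}$ and the second to $\hat f_{\lambda}$. If $\hat f_{\lambda}\in S_{\hat m(\lambda)}$, then
\[
1\le\RR_{q}(P)\le d_{q}^{2}(P,\hat f_{\lambda})+D_{q}(S_{\hat m(\lambda)})+\Delta_{\hat m(\lambda)},
\]
and \eqref{oracle} follows by integration in $\xi$.
\end{proof}

Taking all the points of the models as estimators gives a model selection rule.

\begin{cor}\label{C2}
Let $\tilde f$ minimize $\crit$ over $\bigcup_{m}S_{m}$. For every $P$ and every $q$,
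\[
\E\left[d_{q}^{2}(P,\tilde f)\right]\le C\inf_{m\in\M}\left\{d_{q}^{2}(P,S_{m})+D_{q}(S_{m})+\Delta_{m}\right\}.
\]
\end{cor}

As $P$ is arbitrary, these bounds are robust. If $k$ of the marginals of $q_{f}$ are replaced by arbitrary distributions, $\RR_{q}$ increases by at most $k$ and the risk for the loss $d_{q}^{2}(f,\cdot)$ remains below $C[\RR_{q}(q_{f})+k]$.

\section{Variable selection and nonparametric regression}\label{S4}
To use the preceding results, it remains to bound $D_{q}$.

\begin{prop}\label{P4}
$(i)$ If $V$ is a linear subspace of $\R^{n}$ and $R>0$, then
\[
D_{q}\big(V\cap[-R,R]^{n}\big)\le C(\dim V+1)\log(2+R\norm{q}_{\infty}).
\]
$(ii)$ Let $\gamma\in[1,2]$ and $\alpha,B>0$. Assume that $h_{q}^{2}(t)\le B|t|^{\gamma}$ for all $t$. Assume also that, for all $\delta>0$, $S$ is covered by at most $\exp(B\delta^{-1/\alpha})$ balls of radius $\delta$ for the norm $(n^{-1}\sum_{i}|t_{i}|^{\gamma})^{1/\gamma}$. Then $D_{q}(S)\le C(\kappa,B)\,n^{1/(1+\alpha\gamma)}$.
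\end{prop}

\begin{pb}[Complete variable selection]
We are given $p$ predictors in $\R^{n}$, on which nothing is assumed, and a bound $R$. For $m\subset\{1,\ldots,p\}$, let $S_{m}$ be the intersection of $[-R,R]^{n}$ with the span of the predictors indexed by $m$.
\end{pb}

The weights $\Delta_{m}=|m|\log(ep/|m|)+|m|+1$ satisfy \eqref{kraft}. Corollary~\ref{C2} and Proposition~\ref{P4}$(i)$ give the following result.

\begin{cor}
The selected estimator satisfies, for every $P$ and every $q$,
\[
\E\left[d_{q}^{2}(P,\tilde f)\right]\le C\inf_{m}\left\{d_{q}^{2}(P,S_{m})+(|m|+1)\log(2+R\norm{q}_{\infty})+|m|\log\frac{ep}{|m|}\right\}.
\]
\end{cor}

This is the counterpart of the variable selection bound in Section~7 of \citet{Baraud}, with neither knowledge nor regularity of $q$. For Cauchy errors it bounds a quadratic loss, although the errors have no mean. For errors uniform on $[-a,a]$, the loss in Example~\ref{exS} is $\sum_{i}1\wedge(|\tilde f_{i}-f_{i}|/2a)$. If $f$ involves $k\ge1$ predictors and $R/a$ is bounded, the same estimator then has a mean absolute error of order at most $ak\log(ep/k)/n$. The bound $R$ can itself be selected among the $2^{j}$, $j\in\Z$, by adding $2\log(|j|+2)+1$ to the weights.

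\begin{pb}[Nonparametric classes]
We have $f_{i}=F(x_{i})$ for given points $x_{i}\in[0,1]$, and $F$ belongs to a H\"older ball of smoothness $\alpha$, or is monotone with values in $[0,1]$.
\end{pb}

The covering condition of Proposition~\ref{P4}$(ii)$ holds, with $\alpha=1$ in the monotone case; see Theorems~2.7.1 and~2.7.5 in \citet{VW}. Hence
\[
n^{-1}\,\E\left[d_{q}^{2}(f,\tilde f)\right]\le C'n^{-\alpha\gamma/(1+\alpha\gamma)},
\]
where $C'$ depends on the class, on $\kappa$ and on $B$. This is the rate $n^{-2\alpha/(1+2\alpha)}$ in squared error for regular errors, and $n^{-\alpha/(1+\alpha)}$ in absolute error for uniform or exponential ones. The estimator does not use $\gamma$. Countably many such classes can be handled together with those of the first problem.

\section{Lower bounds}\label{S5}
We now compare $D_{q}(S)$ with the best risk available to a statistician who knows $q$. Let $S\subset[-R,R]^{n}$ and $p\in(0,1]$. Suppose that \eqref{reg} holds with $f\in S+\CC$, that $q$ is known, and that each pair $(i,X_{i})$ is revealed with probability $p$, independently of everything else. Let $R^{*}_{q}(S,p)$ be the minimax risk in this experiment for the loss $d_{q}^{2}$.

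Denote the Kullback divergence by ${\rm KL}$. Let $L\ge1$ be a number for which some density $\bar q$ satisfies
\begin{equation}\label{defL}
{\rm KL}\big(q(\cdot-t),\bar q\big)\le L\left[h_{q}^{2}(t)+n^{-1}\right]\quad\mbox{for all }|t|\le4R.
\end{equation}
For the Gaussian, Laplace, logistic and Student densities, both ${\rm KL}(q(\cdot-t),q)$ and $h_{q}^{2}(t)$ are of order $t^{2}$ on bounded sets. One can then take $\bar q=q$ and $L$ independent of $n$.

\begin{thm}\label{T2}
For every $S\subset[-R,R]^{n}$,
\begin{equation}\label{low1}
D_{q}(S)\le C\left[1+R_{q}^{*}(S,c/L)\right].
\end{equation}
If $S$ is convex, then
\begin{equation}\label{low2}
D_{q}(S)\le C'L^{2}\left[1+R_{q}^{*}(S,1)\right],
\end{equation}
where $C'$ only depends on $\kappa$ and on an upper bound for $R\norm{q}_{\infty}$. For every $q$, condition \eqref{defL} holds with $L=4+2\log[n(1+8R\norm{q}_{\infty})]$.
\end{thm}

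Combine this with Corollary~\ref{C2} for the single model $S$. For regular errors and every bounded $S$, our estimator does as well, up to constants, as a statistician who knows $q$ and sees a fixed fraction of the sample. If $S$ is convex, it does as well as one who sees the whole sample. For all the other densities of our two examples, the same holds with logarithmic factors.

The logarithm cannot be removed from \eqref{low1}. In Example~\ref{exS}, let $q$ be uniform on $[-1/2,1/2]$, and let $S$ consist of the indicators of $\lfloor n/k\rfloor$ disjoint sets of $k=\lfloor\log n\rfloor$ indices. For large $n$ we have $D_{q}(S)\ge k$. But one observation in the right set identifies $f$, so that $R_{q}^{*}(S,p)\le2k(1-p)^{k}\le1/p$. We do not know whether some estimator can match $R_{q}^{*}(S,c)$, up to constants, for all $S$ and all $q$.

\section{Proofs}\label{S6}
We begin with a remark on Example~\ref{exA}. Subtracting a median from $t\in\R^{n}$ does not change the pairs of Section~\ref{Stest}. Afterwards, $t_{i}\ge0\ge t_{j}$ in each pair, and the unpaired coordinate, if any, is $0$. We then say that $t$ is {\it centred}. In Example~\ref{exS}, every $t$ is called centred. By the monotonicity and the subadditivity of $h_{q}$, a centred $t$ satisfies in both examples
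\begin{equation}\label{centre}
H_{q}^{2}(t)\le2\sum_{b}h_{q}^{2}(\delta_{b})\le4\,d_{q}^{2}(t,0).
\end{equation}

\subsection{Proof of Proposition~\ref{P1}}
On $J$ we have $\Gamma'=1/\ell$, and $\log[G(1-G)]$ is a $1$-Lipschitz function of $\Gamma$. By \eqref{CR}, $\log\ell$ is therefore a $(\kappa+1)$-Lipschitz function of $\Gamma$. It follows that, whenever $|\Gamma(x')-\Gamma(x)|\le a$,
\begin{equation}\label{slow}
\ell(x')\asymp\ell(x)\quad\mbox{and}\quad|x'-x|\asymp\ell(x)\,|\Gamma(x')-\Gamma(x)|,
\end{equation}
with constants that depend on $\kappa$ and $a$. Since $\Gamma$ maps $J$ onto $\R$, there is $c_{1}\in(0,1)$ such that $x\in J$ and $|t|\le c_{1}\ell(x)$ imply $x+t\in J$ and $|\Gamma(x+t)-\Gamma(x)|\le1$. For all other pairs $(x,t)$ with $t\ne0$, we have $\chi(t,x)\ge c_{1}$.

Distinguishing these two cases, we obtain from \eqref{slow}
\begin{equation}\label{chi}
\chi(t,x+t)\le C\chi(t,x),\qquad|\Gamma(x+t)-\Gamma(x)|\ge c\chi(t,x),
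\end{equation}
the latter for $x\in J$, with $\Gamma=\pm\infty$ outside $J$. We also obtain $(i)$, by \eqref{CR} and the inequality $|a-a'|\le(a+a')|\log(a/a')|$.

For $(ii)$ we may assume that $t>0$. Let $M$ be the probability with density $[q+q(\cdot-t)]/2$, and let $\beta=[q(\cdot-t)-q]/[q(\cdot-t)+q]$. Then
\[
h_{q}^{2}(t)\le\int\beta^{2}\,dM\le2h_{q}^{2}(t).
\]
By $(i)$, $|\beta(x)|\le C\chi(t,x)$. With \eqref{chi}, this gives $h_{q}^{2}(t)\le C\int\chi^{2}(t,x)q(x)\,dx$.

Conversely, for $x\in J$, the $M$-averages of $\beta$ over $(x,+\infty)$ and of $-\beta$ over $(-\infty,x)$ are
\[
\beta_{+}(x)=\tanh\left[\frac12\log\frac{1-G(x-t)}{1-G(x)}\right],\qquad
\beta_{-}(x)=\tanh\left[\frac12\log\frac{G(x)}{G(x-t)}\right].
\]
The two logarithms are nonnegative and add up to $\Gamma(x)-\Gamma(x-t)$. By \eqref{chi}, $\beta_{+}(x)\vee\beta_{-}(x)\ge c\chi(t,x)$. Hardy's inequality gives $\int_{J}\beta_{\pm}^{2}\,dM\le4\int\beta^{2}\,dM$. Since $q(x)\,dx\le2\,dM$, $(ii)$ follows.

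For $0<u\le1/2$, put $I(u)=q(x(u))\vee q(x(1-u))$. Then $(ii)$ can be written as
\begin{equation}\label{quant}
h_{q}^{2}(t)\asymp\int_{0}^{1/2}\left(1\wedge\frac{|t|I(u)}u\right)^{2}du.
\end{equation}
We have $I(u')\le2I(u)$ for $u'\le u$. This is clear in Example~\ref{exS}, and follows in Example~\ref{exA} from the monotonicity of $q/G$ and $q/(1-G)$.

Write \eqref{quant} for $\theta t$ and split the integral at $u=\theta/2$. Substituting $u=\theta u'$ shows that the first part is at most $C\theta h_{q}^{2}(t)$. The second part is at most $2\theta t^{2}\norm{q}_{\infty}^{2}$. Finally, $I\ge cI(1/2)\ge c\norm{q}_{\infty}/2$ on $[1/4,1/2]$ by \eqref{CR}. Hence $h_{q}(t)\ge c(1\wedge|t|\norm{q}_{\infty})$, and $t^{2}\norm{q}_{\infty}^{2}\le C(1+t^{2}\norm{q}_{\infty}^{2})h_{q}^{2}(t)$. This proves $(iii)$.

\subsection{Three lemmas}
The squared Hellinger distance is subadditive on products. Grouping the observations into blocks therefore does not increase $H$.

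\begin{lemma}\label{L1}
Let $Y=\sum_{b}\phi_{b}(Z_{b})$, where the $Z_{b}$ are independent with distributions $P_{b}$ and $0\le\phi_{b}\le1$. Let $Q_{b}$ be other distributions, and put $\mu=\sum_{b}\int\phi_{b}\,dQ_{b}$. With probability at least $1-2e^{-\xi}$,
\[
|\sqrt Y-\sqrt\mu|\le\sqrt2\,H(P,Q)+\sqrt\xi.
\]
\end{lemma}

\begin{proof}
Let $\mu'=\E Y$. The triangle inequality in $L^{2}$ gives $|\sqrt{\mu'}-\sqrt\mu|\le\sqrt2H(P,Q)$. Moreover, $\log\E e^{\lambda Y}\le(e^{\lambda}-1)\mu'$ for all real $\lambda$. Take $e^{\lambda}=\sqrt{y/\mu'}$ and use $\lambda\ge1-e^{-\lambda}$. Chernoff's method then bounds the tail of $Y$ beyond $y$, on either side of $\mu'$, by $\exp[-(\sqrt y-\sqrt{\mu'})^{2}]$.
\end{proof}

\begin{lemma}\label{L2}
Let $P$ and $Q$ be two distributions on the same space, and let $s$ and $a$ be statistics with $|s|\le1$. Let $\beta^{P}(a)$ and $\beta^{Q}(a)$ be versions, with values in $[-1,1]$, of the conditional means of $s$ given $a$. Then
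\[
\E_{P}\left[(\beta^{P}-\beta^{Q})^{2}\right]\le49\,h^{2}(P,Q).
\]
\end{lemma}

\begin{proof}
Put $\phi=\beta^{P}-\beta^{Q}$, $\psi=\phi\,(s-\beta^{Q})$, $h=h(P,Q)$ and $A^{2}=\E_{P}\phi^{2}$. Then $\E_{P}\psi=A^{2}$, $\E_{Q}\psi=0$ and $|\psi|\le2|\phi|\le4$. Also, $(\E_{Q}\phi^{2})^{1/2}\le A+2\sqrt2h$. By the Cauchy--Schwarz inequality,
\[
A^{2}\le\sqrt2h\left[(\E_{P}\psi^{2})^{1/2}+(\E_{Q}\psi^{2})^{1/2}\right]\le4\sqrt2\,hA+8h^{2}.
\]
Hence $A\le(4+2\sqrt2)h\le7h$.
\end{proof}

\begin{lemma}\label{L3}
Let $N_{\pm}$ be the counts of the list $X-g$, and let $\nu_{-}=nG$ and $\nu_{+}=n(1-G)$. For each $\gamma\in(0,1)$ there is $A(\gamma)$ with the following property. If $\xi\ge1$ and $K\ge A(\gamma)[H^{2}(P,q_{g})+\xi]$, then with probability at least $1-7e^{-\xi}$,
\[
|N_{\pm}(x)-\nu_{\pm}(x)|\le\gamma K^{1/4}(\nu_{\pm}(x)+K)^{3/4}\quad\mbox{for all }x\in\R.
\]
\end{lemma}

\begin{proof}
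We treat $N_{-}$, the other case being symmetric. For $1\le j<2n/(\gamma K)$, define $x_{j}$ by $\nu_{-}(x_{j})=j\gamma K/2$. Apply Lemma~\ref{L1} at $x_{j}$, with $Q=q_{g}$ and $\xi+2\log j$ in place of $\xi$. Outside a set of probability $(\pi^{2}/3)e^{-\xi}$, we get for all $j$
\[
\left|\sqrt{N_{-}(x_{j})}-\sqrt{\nu_{-}(x_{j})}\right|\le Cj^{1/4}\sqrt{K/A(\gamma)}.
\]
If $A(\gamma)$ is large enough, this implies $|N_{-}(x_{j})-\nu_{-}(x_{j})|\le(\gamma/2)K^{1/4}\nu_{-}(x_{j})^{3/4}$. Add the points $\pm\infty$, at which $N_{-}=\nu_{-}$. Both functions are nondecreasing, and $\nu_{-}$ increases by at most $\gamma K/2$ between consecutive points. The result follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P2}}
Condition on the $a_{b}$ and on the unpaired residual, if there is one. The vectors $u^{K}$ are then fixed, and the $s_{b}$ are independent with means $\beta_{b}^{P}=\E[s_{b}|a_{b}]$. By Hoeffding's inequality and a union bound, with probability at least $1-Ce^{-\xi}$,
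\[
|\langle s-\beta^{P},u^{K}\rangle|\le\|u^{K}\|\left(\sqrt{2\xi}+2\sqrt{\log K}\right)\quad\mbox{for all }K.
\]
Let $Q$ be another $n$-tuple of distributions. Lemma~\ref{L2}, and Lemma~\ref{L1} applied to the variables $(\beta_{b}^{P}-\beta_{b}^{Q})^{2}/4$, show that $\|\beta^{P}-\beta^{Q}\|\le7H(P,Q)+2\sqrt\xi$ with probability at least $1-2e^{-\xi}$. Thus, with probability at least $1-Ce^{-\xi}$, for all $K$,
\begin{equation}\label{key}
|\langle s-\beta^{Q},u^{K}\rangle|\le\|u^{K}\|\left(7H(P,Q)+4\sqrt\xi+2\sqrt{\log K}\right).
\end{equation}

Take first $Q=q_{g+c}$, where $c\in\CC$ is such that $H(P,Q)\le d_{q}(P,g)+1$. By symmetry in Example~\ref{exS} and by exchangeability in Example~\ref{exA}, we may take $\beta^{Q}=0$. This proves \eqref{null}.

We turn to \eqref{power}. After adding elements of $\CC$ to $g'$ and then to $g$, we may assume that $\rho=H(P,q_{g'})\le d_{q}(P,g')+1$ and that $t=g'-g$ is centred. Put $y=\sum_{b}h_{q}^{2}(\delta_{b})$. By \eqref{centre},
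\[
d_{q}(P,g)\le H(P,q_{g})\le\rho+\sqrt{2y}.
\]
It suffices to show that $\sqrt y\le C[T(g,g')+\rho+\sqrt\xi]$. We may therefore assume that $y\ge12(\rho^{2}+\xi)$. Then $H^{2}(P,q_{g})+\xi\le6y$. We take $Q=q_{g'}$ and $K=\lceil6A(1/40)\,y\rceil$. Each of the three steps below holds with probability at least $1-Ce^{-\xi}$.

\medskip
\noindent{\it Step 1: the weights.}
Let $N_{\pm}$ be the counts of the list used in $\hat\ell_{K}$. Let $\nu_{\pm}$ be as in Lemma~\ref{L3}, multiplied by $2$ in Example~\ref{exS}. By that lemma,
\[
|N_{\pm}-\nu_{\pm}|\le(\nu_{\pm}+K)/20\quad\mbox{on }\R.
\]
Call $x$ {\it deep} if $N_{-}(x)\wedge N_{+}(x)>K$. For such an $x$, the ratios $\nu_{\pm}(x)/N_{\pm}(x)$ lie in $[19/21,21/19]$, and in particular $x\in J$. It follows that, for any $x'$,
\begin{align*}
\nu_{\pm}(x')\le\tfrac14\nu_{\pm}(x)&\ \Longrightarrow\ N_{\pm}(x')\le0.35\,N_{\pm}(x),\\
\nu_{\pm}(x')\ge\tfrac34\nu_{\pm}(x)&\ \Longrightarrow\ N_{\pm}(x')\ge0.59\,N_{\pm}(x).
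\end{align*}
To multiply $\nu_{-}$ or $\nu_{+}$ by $3/4$, one must change $\Gamma$ by at least $\log(4/3)$. To divide the smaller of the two by $4$, it suffices to change $\Gamma$ by $\log8$. By \eqref{slow}, $\hat\ell_{K}(x)\asymp\ell(x)$ at all deep points. At the other points $\hat\ell_{K}=0$.

Hence $\hat\chi_{K}\ge c\chi$ everywhere, and $\hat\chi_{K}\le C\chi$ at deep points. At most $2K$ residuals are not deep. With $\chi_{b}=\max_{i\in b}\chi(\delta_{b},r_{i})$, we obtain
\[
u_{b}^{K}\ge c\chi_{b}\quad\mbox{and}\quad\|u^{K}\|^{2}\le2K+C\sum_{b}\chi_{b}^{2}.
\]
Under $q_{g}$, the mean of $\sum_{b}\chi_{b}^{2}$ is at most $Cy$, by Proposition~\ref{P1}$(ii)$. Lemma~\ref{L1} then gives $\|u^{K}\|^{2}\le Cy$.

\medskip
\noindent{\it Step 2: the sign and the size of the biases.}
We claim that $0\le\beta_{b}^{Q}\le C\chi_{b}$ for the versions given below. In Example~\ref{exS},
\[
\beta_{b}^{Q}=\frac{q(a_{b}-\delta_{b})-q(a_{b}+\delta_{b})}{q(a_{b}-\delta_{b})+q(a_{b}+\delta_{b})}.
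\]
The claim follows from unimodality and Proposition~\ref{P1}$(i)$. In Example~\ref{exA}, write $a_{b}=(x,x')$. Then
\[
\beta_{b}^{Q}=\frac{q(x'-t_{i})q(x-t_{j})-q(x-t_{i})q(x'-t_{j})}{q(x'-t_{i})q(x-t_{j})+q(x-t_{i})q(x'-t_{j})}.
\]
The numerator is nonnegative by log-concavity, since $x'\ge x$ and $t_{i}\ge t_{j}$. When the denominator is positive, $\beta_{b}^{Q}=(\alpha+\alpha')/(1+\alpha\alpha')\le|\alpha|+|\alpha'|$, where
\[
\alpha=\frac{q(x'-t_{i})-q(x'-t_{j})}{q(x'-t_{i})+q(x'-t_{j})},\qquad
\alpha'=\frac{q(x-t_{j})-q(x-t_{i})}{q(x-t_{j})+q(x-t_{i})}.
\]
As $t$ is centred, $|t_{i}|\vee|t_{j}|\le\delta_{b}$. Proposition~\ref{P1}$(i)$ proves the claim.

\medskip
\noindent{\it Step 3: the total bias.}
Let $p$ be the density under $Q$ of the residuals of the block $b$. Let $\check p$ be its image by the reflection in Example~\ref{exS}, and by the exchange of coordinates in Example~\ref{exA}. Then
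\[
\E_{Q}\left[(\beta_{b}^{Q})^{2}\right]=\frac12\int\frac{(p-\check p)^{2}}{p+\check p}\ge h^{2}(p,\check p)\ge h_{q}^{2}(\delta_{b}).
\]
The last inequality holds in the first case because $h(p,\check p)=h_{q}(2\delta_{b})$, and in the second by passing to the first marginals. By Lemma~\ref{L1},
\[
\|\beta^{Q}\|\ge\sqrt y-\sqrt2\rho-\sqrt\xi\ge\sqrt y/2.
\]

\medskip
By Steps 1 and 2, $u_{b}^{K}\ge c\beta_{b}^{Q}\ge0$. Hence $\langle\beta^{Q},u^{K}\rangle\ge c\|\beta^{Q}\|^{2}\ge cy$, while $\|u^{K}\|\le C\sqrt y$. Inequality \eqref{key} yields
\[
T(g,g')\ge c\sqrt y-7\rho-4\sqrt\xi-4\sqrt{\log K}.
\]
Since $K\le Cy$, the last term is at most $c\sqrt y/2+C$ in absolute value. This completes the proof.

\subsection{Proof of Proposition~\ref{P3}}
$(i)$ By \eqref{slow}, $u/I(u)\asymp w_{k}$ for $u\in[k/n,2k/n]$. For $k=K,2K,\ldots,K_{0}$, these intervals lie in $(0,1/2]$ and have disjoint interiors. Thus \eqref{quant} gives $\varphi_{v}\le Ch_{q}^{2}$.

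The same intervals cover $[K/n,1/4]$. On $[1/4,1/2]$ we have $u/I(u)\asymp w_{K_{0}}$. For $\theta'\in(0,1)$, we have $u/I(u)\ge c(\theta')w_{K}$ on $[\theta'K/n,K/n]$, again by \eqref{slow}. Bounding the integrand of \eqref{quant} by $1$ on $(0,\theta'K/n)$, we get
\[
h_{q}^{2}\le C(\theta')\varphi_{v}+C\theta'K/n.
\]
It remains to sum over the coordinates, take the infimum over $\CC$, and choose $\theta'$ such that $C\theta'\le\theta^{2}$.

$(ii)$ The gaps do not change when an element of $\CC$ is added to $g$. We may thus assume that $H^{2}(P,q_{g})\le d_{q}^{2}(P,g)+1$. Let $\gamma\le1/6$ and $A_{1}\ge2A(\gamma)$, and work on the event of Lemma~\ref{L3}.

Let $k\in[K,n/2]$ be an integer and $\beta=3\gamma(K/k)^{1/4}$. The count $N_{-}$ is smaller than $k$ at $x((1-\beta)k/n)$, and at least $k$ at $x((1+\beta)k/n)$. So $z_{k}$ lies between these two points, at which $\Gamma$ differs from $\Gamma(x(k/n))$ by at most $C\beta$. By \eqref{slow},
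\[
|z_{k}-x(k/n)|\le C\beta\,\ell(x(k/n)).
\]
For $k\le K_{0}$, both $\ell(x(k/n))$ and $\ell(x(2k/n))$ are of the order of $x(2k/n)-x(k/n)$. Hence $z_{2k}-z_{k}$ estimates this gap with a relative error at most $C\gamma(K/k)^{1/4}$. The same holds in the upper tail. A small enough $\gamma$ gives \eqref{gaps}.

\subsection{Proof of Theorem~\ref{T1}}\label{Smain}
\

\medskip
\noindent{\it The constants.}
Let $C_{0}$, $C_{1}$, $A_{1}$ and $C(\theta)$ be as in Propositions~\ref{P2} and~\ref{P3}. Put $\eta=(16C_{1}^{2})^{-1}\wedge(2A_{1})^{-1}$. Choose $\theta$, and then $\epsilon$, so small that
\begin{equation}\label{choice}
2C_{0}^{2}\left[2\theta+2C(\theta)\epsilon+4\epsilon\right]\le\sqrt\eta.
\end{equation}
In particular $9\epsilon^{2}\le\eta$. Let $C_{2}=3\vee(4C(1)+1)$, $\tau=C_{2}^{2}/\epsilon^{2}$ and $A=32C_{1}^{2}/\epsilon^{2}$.

Write $\RR=\RR_{q}(P)\ge1$ and $d(g)=d_{q}(P,g)$. Both $d^{2}$ and $\crit$ are bounded by $n$. The theorem is therefore trivial unless $n\ge4$ and $K_{0}\ge A(\RR+\xi)$, which we now assume. Let $j^{*}$ be the largest $j$ such that $K_{j}\ge A(\RR+\xi)$. Fix $m$ and $g^{*}\in S_{m}$ with $d^{2}(g^{*})+D_{q}(S_{m})+\Delta_{m}\le2\RR$. For $j\le j^{*}$,
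\begin{equation}\label{small}
d^{2}(g^{*})+D_{q}(S_{m})+\Delta_{m}\le\frac{\epsilon^{2}K_{j}}{16C_{1}^{2}}.
\end{equation}

\medskip
\noindent{\it The model $S_{m}$ provides good candidates.}
Let $y>D_{q}(S_{m})$. A subset of $S_{m}$ of $d_{q}$-diameter at most $4\sqrt y$ can be split into at most $N_{q}(S_{m},y)\le e^{y/\tau}$ parts of diameter at most $2\sqrt y$. To see this, cover it by the balls of radius $\sqrt y$ around a maximal $\sqrt y$-separated subset. We iterate and sum a geometric series. If $\delta^{2}\ge16D_{q}(S_{m})$, a subset of diameter at most $\rho$ can thus be split into at most $e^{\rho^{2}/\tau}$ parts of diameter at most $\delta$.

Let $v$ be a faithful profile of depth $K=K_{j}$, with $j\le j^{*}$. Take $\rho=C_{2}\sqrt K$ and $\delta=\epsilon\sqrt K/C_{1}$, which \eqref{small} allows. By Proposition~\ref{P3}$(i)$, any subset of $S_{m}$ of $d_{q}$-diameter at most $C_{2}\sqrt K$ splits into at most $e^{\epsilon^{2}K}$ parts of $d_{v}$-diameter at most $\epsilon\sqrt K$. This has two consequences.
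\begin{itemize}
\item[(a)] A $d_{v}$-ball of radius $2\sqrt K$ has $d_{q}$-diameter at most $C_{2}\sqrt K$, so $m$ is admissible for $v$. By the maximality of $\SS_{m}(v)$, some $g^{\circ}\in\SS(v)$ satisfies $d_{v}(g^{\circ},g^{*})\le\epsilon\sqrt K$.
\item[(b)] The whole of $S_{m}$ has $d_{q}$-diameter at most $\sqrt n\le C_{2}\sqrt{K_{0}}$. Hence, for a faithful $v$ of depth $K_{0}$, some $g^{\circ}\in\SS_{0}$ satisfies $d_{v}(g^{\circ},g^{*})\le\epsilon\sqrt{K_{0}}$.
\end{itemize}

\medskip
\noindent{\it The possible profiles.}
Let $\LL_{j}$ be the set of the profiles of depth $K_{j}$ that \eqref{round} can produce from numbers $\hat w_{k}$ satisfying \eqref{gaps} with $K=K_{j}$. This set depends on $U$ but not on $X$, and all its elements are faithful.

Put $e_{k}=(K_{j}/k)^{1/4}/4$. The coordinate $v_{k}$ can take at most two values. It takes only one unless $\log_{2}w_{k}+U_{k}$ is within $e_{k}$ of an integer, which has probability $2e_{k}$. Since the $U_{k}$ are independent and $\sum_{k}e_{k}\le2$,
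\[
\E|\LL_{j}|^{2}\le\prod_{k}(1+6e_{k})\le C.
\]
Set $\NN_{0}=\SS_{0}$ and, for $1\le j\le j^{*}$,
\[
\NN_{j}=\bigcup_{v\in\LL_{j-1}}\left\{g\in\SS(v):\ d_{v}(g,g^{*})\le2\sqrt{K_{j-1}}\right\}.
\]
These sets do not depend on $X$. As $K_{j-1}=2K_{j}$, they satisfy $\E|\NN_{j}|^{2}\le Ce^{8\epsilon^{2}K_{j}}$.

\medskip
\noindent{\it The good event.}
Let $\xi_{j}=9\epsilon^{2}K_{j}$, and let $\Omega_{j}$ be the event on which the following two properties hold.
\begin{itemize}
\item Inequalities \eqref{null} and \eqref{power}, with $\xi_{j}$ in place of $\xi$, hold for all pairs in $\NN_{j}$.
\item For every $g\in\NN_{j}$ with $d^{2}(g)\le\eta K_{j}$, the empirical profile of depth $K_{j}$ at $g$ is defined and belongs to $\LL_{j}$.
\end{itemize}
We have $\xi_{j}\ge1$ and $A_{1}(\eta K_{j}+\xi_{j})\le K_{j}$. Apply Propositions~\ref{P2} and~\ref{P3}$(ii)$ conditionally on $U$. A union bound shows that $\Omega_{j}$ fails with probability at most $Ce^{-\xi_{j}}\E|\NN_{j}|^{2}\le Ce^{-\epsilon^{2}K_{j}}$. Since $\epsilon^{2}K_{j^{*}}\ge1+\xi$, all the $\Omega_{j}$ with $j\le j^{*}$ hold with probability at least $1-Ce^{-\xi}$. From now on we work on this event.

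\medskip
\noindent{\it The induction.}
We show that, for all $j\le j^{*}$, the procedure defines $g_{j}$ and $B_{j}$, and that
\begin{equation}\label{induc}
d^{2}(g_{j})\le\eta K_{j}\quad\mbox{and}\quad v^{j}\in\LL_{j}.
\end{equation}

We first check that the set from which $g_{j}$ is chosen is included in $\NN_{j}$, and contains a point $g^{\circ}$ such that
\begin{equation}\label{gcirc}
d_{q}(g^{\circ},g^{*})\le(C(\theta)\epsilon+\theta)\sqrt{2K_{j}}.
\end{equation}
For $j=0$, this follows from (b) and Proposition~\ref{P3}$(i)$. For $j\ge1$, assume \eqref{induc} at rank $j-1$ and put $v=v^{j-1}$. Then
\[
d_{v}(g_{j-1},g^{*})\le C_{1}(\sqrt\eta+\epsilon)\sqrt{K_{j-1}}\le\tfrac12\sqrt{K_{j-1}}.
\]
Hence $\SS(v)\cap B_{j-1}\subset\NN_{j}$, and this set contains the point $g^{\circ}$ given by (a). Proposition~\ref{P3}$(i)$ gives \eqref{gcirc}.

Now \eqref{winner}, \eqref{small}, \eqref{gcirc} and \eqref{choice} yield
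\[
d(g_{j})\le2C_{0}^{2}\left[\epsilon+\sqrt2(C(\theta)\epsilon+\theta)+3\epsilon\right]\sqrt{K_{j}}\le\sqrt{\eta K_{j}}.
\]
Since $g_{j}\in\NN_{j}$, the second property of $\Omega_{j}$ gives $v^{j}\in\LL_{j}$. This proves \eqref{induc}.

\medskip
\noindent{\it Conclusion.}
Let $g\in\R^{n}$. If $\crit(g)=n$, then $d^{2}(g)\le\crit(g)$. If $\crit(g)=K_{j}$, then $g\in B_{i}$ for $i=j\wedge j^{*}$. By \eqref{induc} and Proposition~\ref{P3}$(i)$,
\[
d^{2}(g)\le CK_{i}\le C[\crit(g)+K_{j^{*}}].
\]
As $K_{j^{*}}<2A(\RR+\xi)$, the first inequality of the theorem follows.

If $d^{2}(g)>\eta K_{0}$, then $\crit(g)\le n\le8d^{2}(g)/\eta$. Otherwise, let $j$ be the largest index $j\le j^{*}$ such that $d^{2}(g)\le\eta K_{j}$. For all $i\le j$,
\[
d_{v^{i}}(g,g_{i})\le2C_{1}\sqrt{\eta K_{i}}\le\sqrt{K_{i}}.
\]
Hence $\crit(g)\le K_{j}\le(2d^{2}(g)/\eta)\vee K_{j^{*}}$, which gives the second inequality.

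\subsection{Proof of Proposition~\ref{P4}}\label{Spack}
Let $f^{1},\ldots,f^{N}\in[-R,R]^{n}$ have mutual $d_{q}$-distances in $(\sqrt y,4\sqrt y\,]$. Let $t^{j}$ be the centred version of $f^{j}-f^{1}$. By \eqref{centre},
\begin{equation}\label{pack}
\|t^{j}\|_{\infty}\le4R,\qquad H_{q}(t^{j})\le8\sqrt y,\qquad d_{q}(t^{j},t^{k})>\sqrt y\ \ (j\ne k).
\end{equation}

$(i)$ Suppose that the $f^{j}$ belong to $V$, so that the $t^{j}$ belong to $W=V+\CC$. The set
\[
E=\left\{t\in W:\ \norm{t}_{\infty}\le8R,\ H_{q}(t)\le9\sqrt y\right\}
\]
has a positive and finite volume in $W$. By Proposition~\ref{P1}$(iii)$, there is $\theta=c/(1+R^{2}\norm{q}_{\infty}^{2})\le1/2$ such that $H_{q}\le\sqrt y/2$ on $\theta E$. The sets $t^{j}+\theta E$ are then disjoint and contained in $E$. Hence $N\le\theta^{-\dim W}$, and the dimension $D_{q}$ is at most $1\vee\tau(\dim V+1)\log(1/\theta)$.

$(ii)$ Two points in the same ball of radius $\delta$ satisfy $d_{q}^{2}\le Bn(2\delta)^{\gamma}$. Therefore
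\[
D_{q}(S)\le1\vee Bn(2\delta)^{\gamma}\vee\tau B\delta^{-1/\alpha}.
\]
Take $\delta=n^{-\alpha/(1+\alpha\gamma)}$.

\subsection{Proof of Theorem~\ref{T2}}
Let $y\ge4\tau$ be such that $\log N_{q}(S,y)>y/\tau$. Take a corresponding family $f^{1},\ldots,f^{N}$ in $S$ with $\log N>y/\tau$, and define the $t^{j}$ as in Section~\ref{Spack}. The points $f^{1}+t^{j}$ belong to $S+\CC$.

Put the uniform prior on these points, and use the product of the densities $\bar q(\cdot-f_{i}^{1})$ as a reference measure. By \eqref{defL} and \eqref{pack}, the mutual information between the parameter and the revealed observations is at most $pL(64y+1)$. For $p=(260\tau L)^{-1}$, this is at most $y/(4\tau)$. By Fano's inequality, any guess of $j$ is wrong with probability at least $1/2$. Hence $R_{q}^{*}(S,p)\ge y/8$. Thus $D_{q}(S)\le4\tau+8R_{q}^{*}(S,p)$, which is \eqref{low1}.

If $S$ is convex, take $y\ge8\tau L$ and use instead the points $f^{1}+\theta t^{j}\in S+\CC$, with $\theta\in(0,1]$. By Proposition~\ref{P1}$(iii)$, $H_{q}^{2}(\theta t^{j})\le C''\theta y$, where $C''=C(1+R^{2}\norm{q}_{\infty}^{2})\ge1$. For $p=1$ and $\theta=(8\tau C''L)^{-1}$, the mutual information is at most $L(C''\theta y+1)\le y/(4\tau)$. Since $h_{q}(t)\le\lceil1/\theta\rceil h_{q}(\theta t)$, these points are more than $\theta\sqrt y/2$ apart. Fano's inequality now gives $R_{q}^{*}(S,1)\ge\theta^{2}y/32$, and \eqref{low2} follows.

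Finally, let $q^{*}=\sup_{|t|\le4R}q(\cdot-t)$ and $Z=\int q^{*}$. By unimodality, $Z\le1+8R\norm{q}_{\infty}$. Put $\bar q=(1-n^{-1})q+q^{*}/(nZ)$. For $|t|\le4R$ we have $q(\cdot-t)\le nZ\bar q$. By the convexity of $h^{2}$, we also have $h^{2}(q(\cdot-t),\bar q)\le h_{q}^{2}(t)+n^{-1}$. Lemma~5 of \citet{BM} states that
\[
{\rm KL}(p_{1},p_{2})\le2\left(2+\log\norm{p_{1}/p_{2}}_{\infty}\right)h^{2}(p_{1},p_{2})
\]
for any two densities $p_{1},p_{2}$. This gives \eqref{defL} with the announced value of $L$.

\end{document}
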